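\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exam}[equation]{Example}
\newtheorem{dfn}[equation]{Definition}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fii}{\mathfrak{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Var}{\operatorname{Var}}
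\newcommand{\re}{\operatorname{Re}}
\newcommand{\invlim}{\varprojlim}
\newcommand{\dirlim}{\varinjlim}

\title[Characters and invariant measures for direct limit groups]{Characters and Coadjoint Invariant Measures for Direct Limit Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E66, 22E65, 22D25, 43A35, 17B65, 53D17}

\begin{document}

\begin{abstract}
We classify the indecomposable characters of an arbitrary direct limit $G=\dirlim G_n$ of compact semisimple Lie groups, and the ergodic $G$-invariant probability measures on the Lie-Poisson space $\fg^*=\invlim\fg_n^*$. Nothing is assumed about the embeddings or about the number of simple factors. Every indecomposable character factors uniquely into characters of finitary simple quotients of $G$, limits of normalized traces in natural modules, and an exponential built from such traces. Every ergodic measure is uniquely a convolution of measures coming from finitary simple quotients and a Gaussian measure. When the groups $G_n$ are simple, we list all characters and measures explicitly. The main new tool is a pair of estimates for characters of classical groups which are uniform in the rank, the highest weight, and the group element.
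\end{abstract}

\maketitle

\section{Introduction}

For a compact connected Lie group, the orbit method matches two lists: the irreducible characters of the group, and the Liouville measures of its integral coadjoint orbits \cite{Ki}. Colarusso and Lau \cite{CL} set up the geometric side of such a theory for an arbitrary direct limit of algebraic groups. They proved that $\fg^*$ is a Poisson provariety whose symplectic leaves are the coadjoint orbits, and they proposed to pass from this geometry to representations by quantization. This raises the question of what the two lists are for a direct limit of compact groups.

Neither list can be taken over literally. Already $U(\infty)$ is not of type I \cite{SV}, and an infinite-dimensional orbit has no Liouville measure. What survives in the limit are the \emph{indecomposable characters} of $G$, which classify its finite factor representations, and the \emph{ergodic invariant probability measures} on $\fg^*$. These are limits of irreducible characters and of Liouville measures, respectively.

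Both have been determined for special embeddings. The characters of $U(\infty)$ were found by Voiculescu \cite{Vo}. His list is complete by a theorem of Edrei; see \cite{Bo1,VK,OO1}. The groups $SO(\infty)$ and $Sp(\infty)$ are treated in \cite{Bo2,OO2}, and the ergodic measures for these groups are due to Pickrell \cite{Pi} and Olshanski and Vershik \cite{OV}. The closest predecessor of our work is the paper \cite{EI} of Enomoto and Izumi, who classify the characters of the unitary groups of simple AF algebras. In all of these cases the embeddings are diagonal: a natural module restricts to a sum of natural and trivial modules. Arbitrary embeddings have been studied for chains of finite alternating groups \cite{Th}, and for ideals in the enveloping algebra of a locally simple Lie algebra \cite{PP}. The goal of this paper is to determine both lists for arbitrary embeddings of arbitrary compact semisimple groups.

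In more detail, let $G=\dirlim G_n$, where each $G_n$ is a compact simply connected Lie group, and let $\fg=\dirlim\fg_n$. A \emph{finitary quotient} of $\fg$ is a simple quotient which is finite dimensional or isomorphic to $\mathfrak{su}(\infty)$, $\mathfrak{so}(\infty)$, or $\mathfrak{sp}(\infty)$. A \emph{natural module} of $G_n$ is the defining module of one of its classical factors, or the dual of such a module. We call an indecomposable character \emph{linear} if its typical irreducible constituent on $G_n$ is a natural module of growing dimension, up to a tensor factor which becomes trivial in the limit. An \emph{exponent} is a continuous negative definite class function vanishing at the identity. It is \emph{diffuse} if no nonzero summand of it is bounded or comes from a finitary quotient. Precise definitions are in Section \ref{ss:statement}.

\begin{thm}\label{thm:introchar}
{\rm [Theorem \ref{thm:main}, Proposition \ref{p:natural}]}
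The indecomposable characters of $G$ are exactly the convergent products
$$
\chi=\prod_{\fq}\chi_{\fq}\cdot\prod_i\tau_i\cdot e^{-\psi},
$$
where $\chi_\fq$ is an indecomposable character coming from the finitary quotient $\fq$, the $\tau_i$ are linear characters, and $\psi$ is a diffuse exponent. Moreover,
\begin{enumerate}
\item the factors are uniquely determined by $\chi$;
\item each $\tau_i$ has the form $\lim \Tr_{V_n}(g)/\dim V_n$, and $\psi$ is an integral of functions of the form $\lim t_n\Tr_{V_n}(1-g)$, where $V_n$ is a natural module of $G_n$.
\end{enumerate}
\end{thm}

Thus, apart from the known characters of finitary groups, everything is governed by the finitely many natural modules at each level. For the special unitary group of an AF algebra, the data in (2) are traces on the algebra, so they cannot be enumerated in general. They form a finite list if the number of simple factors of $G_n$ is bounded (Corollary \ref{c:width}). Proposition \ref{p:general} reduces the characters of any direct limit of connected Lie groups to Theorem \ref{thm:introchar}.

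On the Lie-Poisson side, the last two factors are replaced by a single Gaussian.

\begin{thm}\label{thm:intromeas}
{\rm [Theorem \ref{thm:measures}]}
The ergodic invariant probability measures on $\fg^*$ are exactly the measures whose Fourier transform is a convergent product
$$
\hat\mu(X)=\prod_\fq\hat\mu_\fq(X)\cdot e^{-B(X)/2}.
$$
Here $\mu_\fq$ is an ergodic invariant measure on the dual of the finitary quotient $\fq$, and $B$ is a nonnegative invariant quadratic form on $\fg$, no nonzero summand of which comes from a finitary quotient. The factors are unique.
\end{thm}

For chains of simple groups, both lists can be written out.

\begin{thm}\label{thm:introsimple}
{\rm [Theorem \ref{thm:simple}, Corollary \ref{c:gauss}]}
Suppose that every $\fg_n$ is simple and that $\fg$ is not finitary. Let $V_n$ be a natural module of $G_n$, and put $r_n=\dim(\fg_1V_n)$ and $f_n(g)=\Tr_{V_n}(1-g)/r_n$. After replacing some of the $V_n$ by their duals, exactly one of the following holds.
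\begin{enumerate}
\item No subsequence of $(f_n)$ converges, and $1$ is the only character of $G$.
\item $f_n\to f$ and $r_n/\dim V_n\to\theta>0$. The indecomposable characters are $\tau^p\bar\tau^q$, where $\tau=1-\theta f$ and $p,q\in\Z_{\geq0}$.
\item $f_n\to f$ and $r_n/\dim V_n\to0$. The indecomposable characters are $e^{-af-b\bar f}$, where $a,b\in\R_{\geq0}$.
\end{enumerate}
In all three cases, the ergodic measures on $\fg^*$ form a half-line of Gaussian measures.
\end{thm}

The geometric list is therefore the same for all of these groups, while the analogue of the integrality condition depends on the embeddings. Case (3) occurs even for chains in which $V_{n+1}$ never contains $V_n$ or its dual (Example \ref{ex:wedge}).

The proof of Theorem \ref{thm:introchar} starts from the ergodic method of Vershik and Kerov \cite{VK}. An argument modelled on Khinchin's factorization theorem for probability laws \cite[Chapter IV]{Pa} reduces the problem to characters which are not products. We identify these by comparing an arbitrary irreducible character of a classical group with a power of the natural character (Theorem \ref{thm:estimates}). To prove uniqueness, we recover each factor of $\chi$ from the values of $\chi$ on suitable elements of $G_n$ as $n\to\infty$.

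Section 2 collects general facts about characters, their products, and finitary quotients. The character estimates are proved in Section 3, and the classification of characters in Section 4. Section 5 describes the factors in terms of natural modules and treats chains of simple groups. Section 6 classifies the invariant measures on $\fg^*$.

\bigskip

\noindent
{\bf Notation.} We write $\Tr$ for the trace and $\tr$ for the normalized trace, and we put $\|x\|_2^2=\tr(x^*x)$ and $\|x\|_{HS}^2=\Tr(x^*x)$. Haar measures have mass one. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. Dependence on other data is always indicated.

\section{Direct limit groups and their characters}

\subsection{Characters and exponents}
Let $\fg_1\subseteq\fg_2\subseteq\cdots$ be compact semisimple Lie algebras with union $\fg$. Let $G_n$ be the simply connected group with Lie algebra $\fg_n$, and let $G=\dirlim G_n$. We speak of restriction to $G_n$ although the map $G_n\to G$ may have a finite kernel. Every direct limit of compact connected semisimple Lie groups is a central quotient of such a group $G$, and its characters are the characters of $G$ which equal $1$ on the kernel.

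Let $G_n=\prod_{w\in W_n}G_w$ be the decomposition into simple factors. For $S\subseteq W_n$ and $g\in G_n$, let $g_S$ be obtained from $g$ by replacing the components outside $S$ by $1$. An irreducible representation $\lambda\in\widehat{G}_n$ is a tensor product of representations $\lambda_w$ of the factors, and $\lambda_S$ denotes the product over $w\in S$. We put $\chi_\lambda=\tr\circ\lambda$.

A \emph{character} of $G$ or $G_n$ is a positive definite class function $\chi$ with $\chi(1)=1$ which is continuous on each $G_m$. It is \emph{indecomposable} if it is an extreme point of the set of characters. We have $\chi|_{G_n}=\sum_\lambda P_n(\lambda)\chi_\lambda$ for a probability measure $P_n$ on $\widehat G_n$. A sequence of functions, defined on $G$ or on larger and larger groups $G_n$, is said to \emph{converge} if it converges uniformly on every $G_m$. The following facts are standard; see \cite{VK} and \cite[\S\S9--10]{Ol}.

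\begin{prop}\label{p:ergodic}
Every character $\chi$ of $G$ is an integral of indecomposable characters. There is a random sequence $(\lambda(n))$, with $\lambda(n)$ distributed according to $P_n$, such that $\chi_{\lambda(n)}(g)$ is a reversed martingale for every $g$. The following are equivalent.
\begin{enumerate}
\item $\chi$ is indecomposable.
\item $\chi_{\lambda(n)}\to\chi$ almost surely.
\item $\int_{G_n}\chi(gkhk^{-1})\,dk\to\chi(g)\chi(h)$ for all $g,h\in G$.
\end{enumerate}
\end{prop}

By (3), if $\fg$ is a direct sum of two ideals, then the indecomposable characters of $G$ are the products of indecomposable characters of the two factors.

An \emph{exponent} on $G_n$ is a function
\begin{equation}\label{eq:exponent}
\psi=\sum_{\lambda\neq1}\nu_n(\lambda)(1-\chi_\lambda),
\end{equation}
where $\nu_n$ is a finite positive measure on $\widehat G_n\setminus\{1\}$. An exponent on $G$ is a function whose restriction to each $G_n$ is an exponent. Exponents form a convex cone which is closed under limits, and $e^{-\psi}$ is a character for every exponent $\psi$. We write $\psi'\leq\psi$ if $\psi-\psi'$ is an exponent. For an exponent $\psi$ and a character $\phi$, put
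$$
\langle\psi\rangle_m=\int_{G_m}\psi,\qquad s_m(\phi)=\langle1-\phi\rangle_m .
$$
Thus $\langle\psi\rangle_m$ is the total mass of $\nu_m$, and $s_m(\phi)$ is the weight of the nontrivial representations in $\phi|_{G_m}$. The bounded exponents on $G$ are the functions $t(1-\phi)$, with $t\geq 0$ and $\phi$ a character.

\begin{lem}\label{l:size}
Let $\psi$ be an exponent and let $\phi,\phi_i$ be characters of $G_m$.
\begin{enumerate}
\item $|\psi|\leq2\langle\psi\rangle_m$. If $\psi$ is real, then $\int\min(1,\psi)\geq\min(\frac12,\langle\psi\rangle_m)$.
\item $\frac34s_m(\phi)\leq s_m(|\phi|^2)\leq2s_m(\phi)$.
\item $c\min(1,\sum s_m(\phi_i))\leq s_m(\prod\phi_i)\leq\min(1,\sum s_m(\phi_i))$.
\item For each neighbourhood $U$ of $1$, there is $c_U>0$, independent of $\psi$, with $\int_U\re\psi\geq c_U\langle\psi\rangle_m$.
\item A family of characters whose absolute values are equicontinuous at $1$ is relatively compact in the uniform norm.
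\end{enumerate}
\end{lem}

\begin{proof}
(1) The first bound is clear. The second follows from it, since $\min(1,\psi)\geq\psi/\max(1,\sup\psi)$.

(2) Put $s=s_m(\phi)$. Nontrivial representations have dimension at least $2$, so $(1-s)^2\leq\int|\phi|^2\leq(1-s)^2+s^2/4$.

(3) The weight of the trivial representation in a product is at least the product of its weights in the factors. This gives the upper bound. For the lower bound, put $f=\sum(1-|\phi_i|^2)$. Then $1-|\prod\phi_i|^2\geq1-e^{-f}\geq\frac12\min(1,f)$, and we apply (1) and (2).

(4) The mean of $\re\chi_\lambda$ over $U$ is less than $1$ for $\lambda\neq1$. It tends to $0$ as $\lambda\to\infty$, because $\int|\chi_\lambda|^2=(\dim\lambda)^{-2}$.

(5) Write $\phi=\tr\circ\pi$ for a representation $\pi$ in a tracial von Neumann algebra. If $|\phi(g)|\geq1-\eps$, then $\pi(g)$ is within $\sqrt{2\eps}$ of a unit scalar in $\|\cdot\|_2$. Hence $\|\pi(ghg^{-1}h^{-1})-1\|_2\leq2\sqrt{2\eps}$ for all $h$. As $g$ ranges over a neighbourhood of $1$, the products of $\dim G_m$ such commutators fill a neighbourhood of $1$, since $\fg_m$ is semisimple. The family is thus equicontinuous at $1$, and hence everywhere.
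\end{proof}

We call a product $\prod\phi_i$ of characters \emph{convergent} if $\sum_is_m(\phi_i)<\infty$ for all $m$. Such a product has countably many nontrivial factors and converges to a character in any order. Part (3) of the lemma gives
\begin{equation}\label{eq:subproduct}
s_m(\chi_{\lambda_S})\leq Cs_m(\chi_\lambda)\qquad(\lambda\in\widehat G_n,\ S\subseteq W_n).
\end{equation}

We will also use the following observation. Suppose that $\psi_n'+\psi_n''\to\psi$, where all the terms are exponents. On each $G_m$, the coefficients of $\psi'_n+\psi''_n$ converge together with their total mass, so they form a tight family. Hence
\begin{equation}\label{eq:summand}
\text{a subsequence of }(\psi_n')\text{ converges to an exponent }\psi'\leq\psi.
\end{equation}

An exponent $\psi$ on $G$ is \emph{purely unbounded} if the only bounded exponent $\psi'\leq\psi$ is $0$.

\begin{lem}\label{l:unbounded}
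An exponent $\psi$ is purely unbounded if and only if, for every $m$,
$$
\lim_{n\to\infty}\sum_\lambda\nu_n(\lambda)s_m(\chi_\lambda)^2=0.
$$
\end{lem}

\begin{proof}
Since $\sum\nu_n(\lambda)s_m(\chi_\lambda)=\langle\psi\rangle_m$, the condition says that the set $A_n=\{\lambda:s_m(\chi_\lambda)\geq\eps\}$ satisfies $\nu_n(A_n)\to0$ for every $\eps>0$. Suppose this fails. The part of the sum (\ref{eq:exponent}) over $A_n$ has mass at most $\langle\psi\rangle_m/\eps$, so (\ref{eq:summand}) gives a nonzero bounded exponent $\psi'\leq\psi$. Conversely, if $t(1-\phi)\leq\psi$, then the sum in the lemma is at least $t\,s_m(\phi)^2$ by convexity.
\end{proof}

\subsection{Limits of products}
Fix a character $\chi$ of $G$, and choose compact neighbourhoods $U_m$ of $1$ in $G_m$ on which $|\chi|>\frac12$. For a factor $\phi$ of $\chi$, put
\begin{equation}\label{eq:D}
D(\phi)=\sum_m\frac{2^{-m}}{\operatorname{vol}U_m}\int_{U_m}\log\frac1{|\phi|}.
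\end{equation}
This functional is additive under products, and $D(\chi)<1$. By Lemma \ref{l:size}(2) and (4),
\begin{equation}\label{eq:Dbound}
s_m(\phi)\leq C_mD(\phi),\qquad\langle\psi\rangle_m\leq C_mD(e^{-\psi}).
\end{equation}
If $\chi_n\to\chi$, define $D_n$ on the factors of $\chi_n$ by keeping in (\ref{eq:D}) those $m$ for which $\chi_n$ is defined and $|\chi_n|>\frac12$ on $U_m$. Then (\ref{eq:Dbound}) holds for $D_n$ when $n$ is large in terms of $m$.

\begin{lem}\label{l:limit}
Suppose that the convergent products $\chi_n=e^{-\psi_n}\prod_i\phi_{n,i}$ converge to $\chi$, and order the $\phi_{n,i}$ so that $D_n(\phi_{n,i})$ decreases with $i$. Then, along a subsequence, each $\phi_{n,i}$ converges to a character $\phi_i$, and $\chi=e^{-\psi}\prod_i\phi_i$ for some exponent $\psi$.
\end{lem}

\begin{proof}
Every subproduct has absolute value at least $|\chi_n|$. By Lemma \ref{l:size}(5), we may assume that $\phi_{n,i}\to\phi_i$ and that $R_{n,k}=e^{-\psi_n}\prod_{i>k}\phi_{n,i}$ converges to a character $R_k$, for all $i$ and $k$. Then $\chi=\phi_1\cdots\phi_kR_k$. By (\ref{eq:Dbound}), the product $\prod\phi_i$ is convergent. Since $R_k=\phi_{k+1}R_{k+1}$, the $R_k$ converge to a character $R$, and $\chi=R\prod\phi_i$.

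Put $\psi_{n,k}=\psi_n+\sum_{i>k}(1-\phi_{n,i})$. We have $D_n(\phi_{n,i})\leq1/i$, and $|z-e^{z-1}|\leq|1-z|^2$ for $|z|\leq1$. So on $G_m$, for large $n$,
$$
|\psi_{n,k}|\leq2C_m,\qquad|R_{n,k}-e^{-\psi_{n,k}}|\leq4C_m^2/k.
$$
Thus $e^{-\psi_{n(k),k}}\to R$ for a suitable sequence $n(k)$. These exponents are uniformly bounded on the connected group $G_m$ and vanish at $1$. They therefore converge to an exponent $\psi$ with $R=e^{-\psi}$.
\end{proof}

\begin{lem}\label{l:replace}
Let $\chi=e^{-\psi}\prod\phi_i$ be indecomposable. Then $\psi$ is purely unbounded. Moreover, the $\phi_i$ can be replaced by indecomposable components of themselves without changing $\chi$ or the numbers $D(\phi_i)$.
\end{lem}

\begin{proof}
If $t(1-\phi)\leq\psi$ with $t>0$, then $\chi=\chi'e^{-t(1-\phi)}=\sum_ke^{-t}t^k\chi'\phi^k/k!$ for a character $\chi'$. Hence $\chi'=\chi$. So $\phi=1$ near the identity, and $\phi=1$ by Lemma \ref{l:size}(4).

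Next write $\chi=\phi_1R$, and express $\phi_1$ as an integral of indecomposable characters $\phi$. For almost every $\phi$ we have $\phi R=\chi$, so that $\phi=\phi_1$ on each $U_m$. Replace $\phi_1$ by such a $\phi$, and continue with $\phi_2,\phi_3,\dots$. The new product is convergent by (\ref{eq:Dbound}). It equals the old one after multiplication by $e^{-\psi}$, because the tails of the old product tend to $1$.
\end{proof}

A character $\chi\neq1$ is \emph{prime} if it is not a product of two characters different from $1$.

\begin{prop}\label{p:khinchin}
\begin{enumerate}
\item Every indecomposable character is a convergent product $e^{-\psi}\prod\phi_i$, with $\psi$ purely unbounded and each $\phi_i$ indecomposable and prime.
\item If $\chi$ is prime and $\prod_i\phi_{n,i}\to\chi$, then one can select a factor for each $n$ so that the selected factors converge to $\chi$ and the product of the others converges to $1$.
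\end{enumerate}
\end{prop}

\begin{proof}
(1) Consider all factorizations $\chi=e^{-\psi}\prod\phi_i$. Lemma \ref{l:limit} and the bound $D(\phi_i)\leq1/i$ show that $\sum D(\phi_i)^2$ attains its infimum. Apply Lemma \ref{l:replace} to a minimizer, and discard the factors equal to $1$. The remaining factors are prime, since splitting one of them would decrease the sum.

(2) Select a factor with the largest value of $D_n$. Every subsequence has a further subsequence as in Lemma \ref{l:limit}, and there $\chi=\phi_1R_1$. If $\phi_1=1$, then all $\phi_i=1$ and $\chi=(e^{-\psi/2})^2$, which is impossible. So $R_1=1$.
\end{proof}

\subsection{Finitary quotients}
Let $\kappa_w$ be the positive definite invariant form on $\fg_w$ for which the long roots have square length $2$. For $v\in W_m$ and $w\in W_n$ with $m\leq n$, the pullback of $\kappa_w$ to $\fg_v$ is $j(v,w)\kappa_v$, where $j(v,w)\in\Z_{\geq0}$ is the Dynkin index \cite{Dy}. Put $j_m(w)=\sum_{v\in W_m}j(v,w)$.

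We call a simple Lie algebra \emph{finitary} if it is finite dimensional or isomorphic to $\mathfrak{su}(\infty)$, $\mathfrak{so}(\infty)$, or $\mathfrak{sp}(\infty)$. For a finitary quotient $\fq$ of $\fg$, let $W_n(\fq)$ be the set of $w\in W_n$ such that $\fg_w$ has nonzero image in $\fq$. A function on $G$ \emph{comes from} $\fq$ if it factors through the corresponding quotient of $G$. The index argument in the next lemma is that of Dimitrov and Penkov \cite{DP}.

\begin{lem}\label{l:finitary}
\begin{enumerate}
\item Let $w_n\in W_n$ be given for infinitely many $n$, and suppose that $j_m(w_n)$ is bounded for each $m$. After passing to a subsequence, there is an ideal $\fii$ such that $\fg/\fii$ is a direct sum of finitary simple Lie algebras, and each element of $\fii$ has zero component in $\fg_{w_n}$ for large $n$.
\item If $\fq$ is a finitary quotient, then $\sum_{w\in W_n(\fq)}j_m(w)$ is bounded in $n$.
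\item If $\fq\neq\fq'$ and $n$ is large in terms of $m$, then $j_m(w)=0$ for all $w\in W_n(\fq)\cap W_n(\fq')$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $j(v,w_n)$ has an eventual value $j(v)$ for each $v$. Then
\begin{equation}\label{eq:harmonic}
j(v)=\sum_{w\in W_n}j(v,w)j(w).
\end{equation}
The $\fg_v$ with $j(v)=0$ span an ideal $\fii$. Pass to $\fg/\fii$, where all $j(w)\geq1$. The integers $\sum_{w\in W_n}j(v,w)$ are nondecreasing in $n$ and at most $j(v)$, so they stabilize. From some level on, each $\fg_w$ with $j(v,w)>0$ therefore lies in a single simple ideal of the next level, with index one. The unions of these chains are simple ideals, and they span $\fg/\fii$. An embedding of index one between compact classical Lie algebras of large rank is either the standard one, or changes the type in the direction $\mathfrak{sp}\to\mathfrak{su}\to\mathfrak{so}$. Hence each union is finitary.

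(2) The normalized invariant form on $\fq$ gives a solution of (\ref{eq:harmonic}) with $j(w)\geq1$ on $W_n(\fq)$.

(3) The two kernels $\fii$ and $\fii'$ span $\fg$, so $\fg_m\subseteq(\fii\cap\fg_n)+(\fii'\cap\fg_n)$ for large $n$.
\end{proof}

\section{Character estimates for the classical groups}

\subsection{Comparison with the natural character}
Give a compact semisimple group the metric defined by minus the Killing form. Its Ricci curvature is $\frac14$. By the theorem of Bakry and \'Emery \cite{BE},
\begin{equation}\label{eq:poincare}
\Var(f)\leq4\int|\nabla f|^2,
\end{equation}
and the heat operator $e^{t\Delta}$ is a contraction from $L^2$ to $L^4$ for $t=2\log3$. Consequently, if $f$ is a sum of eigenfunctions of $-\Delta$ with eigenvalues at most $2$, then
\begin{equation}\label{eq:hyper}
\|f\|_{L^4}\leq C\|f\|_{L^2}.
\end{equation}

Now let $K$ be $SU(N)$, $Spin(N)$, or $Sp(N/2)$, with $N\geq10$. Let $V=\C^N$ be its defining module and $\tau$ the normalized character of $V$. We attach numbers $p,q$ to each $\lambda\in\widehat K$. If $K=SU(N)$ and the highest weight is $\sum m_j\omega_j$ in terms of the fundamental weights, put
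$$
p=\sum_{j\leq N/2}jm_j,\qquad q=\sum_{j>N/2}(N-j)m_j.
$$
In the other cases, write the highest weight as $(l_1,\dots,l_d)$ in the usual coordinates, with $d=\lfloor N/2\rfloor$, and put $p=\sum|l_j|$ and $q=0$. The \emph{degree} of $\lambda$ is $\ell(\lambda)=p+q$.

\begin{thm}\label{thm:estimates}
Let $\lambda\in\widehat K$ have degree $\ell$. Let $g\in K$, and put $\delta=1-|\tau(g)|^2$.
\begin{enumerate}
\item If $\ell\leq N/5$, then $\big|\chi_\lambda(g)-\tau(g)^p\,\overline{\tau(g)}{}^{\,q}\big|\leq C\ell^2\delta/N$.
\item For every $\lambda$, we have $1-|\chi_\lambda(g)|\geq c\min(1,\ell\delta)$.
\end{enumerate}
\end{thm}

For fixed $\lambda$, the approximation in (1) is a familiar consequence of Schur-Weyl duality (cf.\ \cite{EI}). We need the factor $\delta$ and the uniformity in $\ell$.

\begin{proof}
Let $e_1,\dots,e_N$ be the standard orthonormal weight basis of $V$, ordered by decreasing weight. For $SU(N)$, call every index \emph{admissible}. In the other cases the admissible indices are $1,\dots,d$, and the corresponding vectors span an isotropic subspace. Let $u$ be the matrix of $kgk^{-1}$ in $V$, where $k\in K$ is Haar distributed, and write $\tau=\tau(g)$. Then $\E u=\tau$. We claim that for admissible $a,b$,
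\begin{equation}\label{eq:entries}
\E|(u-\tau)_{ab}|^2\leq\frac{N\delta}{N^2-N-2}\leq\frac{4\delta}{3N}.
\end{equation}
For $SU(N)$, the traceless matrices form an irreducible module of dimension $N^2-1$. Otherwise, transposition with respect to the invariant bilinear form splits them into two inequivalent irreducible modules, each of dimension at least $(N^2-N-2)/2$. The matrix unit $E_{ab}$ is then orthogonal to its transpose, so each of its two components has square norm at most $\frac12$. Since $\|u-\tau\|_{HS}^2=N\delta$, Schur orthogonality gives (\ref{eq:entries}).

For any unit vector $x$ in a multiple of $\lambda$, Schur's lemma gives
\begin{equation}\label{eq:coefficient}
\chi_\lambda(g)=\E\langle x,kgk^{-1}x\rangle.
\end{equation}
The two parts of the theorem come from two choices of $x$.

(1) Spin representations have degree at least $(N-1)/4>N/5$. So $\lambda$ is the representation on traceless tensors in $V^{\otimes p}\otimes(V^*)^{\otimes q}$ of some symmetry type for $S_p\times S_q$ \cite{We}. Let $x$ be the normalized projection of
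$$
e_1\otimes\cdots\otimes e_p\otimes e_{p+1}^*\otimes\cdots\otimes e_\ell^*
$$
to this symmetry type. It is traceless, because the indices are distinct and admissible. Let $z$ be the block diagonal $\ell\times\ell$ matrix with blocks $(u_{ab})_{a,b\leq p}$ and $(\bar u_{ab})_{p<a,b\leq\ell}$. Then
$$
\langle x,kgk^{-1}x\rangle=\sum_{\sigma\in S_p\times S_q}\gamma(\sigma)\prod_az_{a,\sigma(a)},
$$
where $\gamma$ is a normalized irreducible character of $S_p\times S_q$.

Let $Z$ be the matrix with zero diagonal and entries $|z_{ab}|$ elsewhere, and put $\rho=\|Z\|_{HS}$. Decompose each $\sigma$ into cycles, and use $|\gamma|\leq1$ and $|z_{aa}|\leq1$. If $\rho\leq\frac12$, the terms with $\sigma\neq1$ contribute at most
$$
\exp\Big(\sum_{j\geq2}\Tr(Z^j)/j\Big)-1\leq\exp\Big(\sum_{j\geq2}\rho^j/j\Big)-1\leq C\rho^2.
$$
If $\rho>\frac12$, they contribute at most $2\leq8\rho^2$, since both the whole sum and the term $\sigma=1$ have modulus at most $1$. By (\ref{eq:entries}), $\E\rho^2\leq C\ell^2\delta/N$.

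Finally, expand $\prod_az_{aa}$ to first order about the point $(\E z_{aa})_a$ of the closed unit polydisc. The constant term is $\tau^p\bar\tau^q$, and the linear term has mean zero. The remainder is at most
$$
\Big(\sum_a|z_{aa}-\E z_{aa}|\Big)^2\leq\ell\sum_a|z_{aa}-\E z_{aa}|^2,
$$
whose mean is at most $C\ell^2\delta/N$. This proves (1).

(2) Let $x$ be a highest weight vector. In the even orthogonal case, we may assume $l_d\geq0$ by applying an outer automorphism. The highest weight vector of the Cartan square of $\lambda$ is $x\otimes x$. It can also be realized as a tensor product of the highest weight vectors $e_1\wedge\cdots\wedge e_j$ and, for $SU(N)$, of their analogues for $V^*$, with $j\leq N/2$. Hence
$$
|\langle x,kgk^{-1}x\rangle|=\prod_\Pi|\det(\Pi u\Pi)|^{m_\Pi},\qquad\sum_\Pi m_\Pi\operatorname{rank}\Pi=\ell.
$$
Here $m_\Pi\geq0$, each $\Pi$ is the projection onto at most $N/2$ admissible coordinates, and the determinant is taken on the range of $\Pi$. With $R=(1-\Pi)u\Pi$, we have $|\det(\Pi u\Pi)|^2=\det(1-R^*R)\leq\exp(-\|R\|_{HS}^2)$. By (\ref{eq:coefficient}),
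$$
|\chi_\lambda(g)|\leq\E e^{-Y/2},\qquad\text{where }Y=\sum_\Pi m_\Pi\|(1-\Pi)u\Pi\|_{HS}^2.
$$
If $\Pi$ has rank $j$, then (\ref{eq:entries}) gives
$$
\E\|(1-\Pi)u\Pi\|_{HS}^2=j-\E\|\Pi u\Pi\|_{HS}^2\geq j\delta-\frac{4j^2\delta}{3N}\geq\frac{j\delta}3.
$$
So $\E Y\geq\ell\delta/3$. The Casimir eigenvalues on $\End V$ are at most $2$, so (\ref{eq:hyper}) applies to each $u_{ab}$. As $Y$ is a nonnegative combination of the $|u_{ab}|^2$, Minkowski's inequality gives $\E Y^2\leq C(\E Y)^2$. By the Paley-Zygmund inequality, $Y\geq\ell\delta/6$ with probability at least $c$. Therefore $1-|\chi_\lambda(g)|\geq c(1-e^{-\ell\delta/12})$.
\end{proof}

\subsection{Restriction to a fixed subgroup}
Call $w\in W_n$ \emph{large} if $G_w$ is one of the groups $K$ above, and let $V_w$ be its defining module. The modules $V_w$ and $V_w^*$, for large $w$, are the \emph{natural modules} of $G_n$. The remaining factors have dimension at most $248$. For these, let $V_w$ be the adjoint module, and give the trivial representation degree $0$ and all others degree $1$.

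Write $\tau_V$ for the normalized character of a module $V$, and put
$$
\tau_w=\tau_{V_w},\qquad N_w=\dim V_w,\qquad r_m(w)=\dim(\fg_mV_w)=N_ws_m(\tau_w).
$$
There are only finitely many $\fg_m$-modules without trivial summands of a given dimension, or of given Dynkin indices. Hence, for fixed $m$, a bound on $r_m(w)$ is equivalent to a bound on $j_m(w)$.

\begin{cor}\label{c:linearize}
Let $\lambda\in\widehat G_n$ and $m\leq n$, and put $s=s_m(\chi_\lambda)$.
\begin{enumerate}
\item $\min\big(1,\sum_w\ell(\lambda_w)s_m(\tau_w)\big)\leq Cs$.
\item There is an absolute constant $\eps_0>0$ with the following property.If $s\leq\eps_0$, then on $G_m$,
$$
\Big|1-\chi_\lambda-\sum_w\big(p(\lambda_w)(1-\tau_w)+q(\lambda_w)(1-\bar\tau_w)\big)\Big|\leq Cs^2,
$$
where the sum is over the large $w$ with $r_m(w)\neq0$.
\end{enumerate}
\end{cor}

\begin{proof}
Put $x_w=\ell(\lambda_w)s_m(\tau_w)$. By Lemma \ref{l:size}(3), Part (1) follows from $s_m(\chi_{\lambda_w})\geq c\min(1,x_w)$. For large $w$, this is obtained by integrating Theorem \ref{thm:estimates}(2) over $G_m$ and using Lemma \ref{l:size}(1) and (2). Suppose $w$ is not large and $x_w\neq0$. Then $\fg_w$ is spanned by at most $248$ conjugates of the image of $\fg_m$, and these have no common fixed vector in $\lambda_w$. So $s_m(\chi_{\lambda_w})\geq1/248$.

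For (2), we have $\sum x_w\leq Cs$ if $\eps_0$ is small. If $x_w\neq0$, then $s_m(\tau_w)\geq1/N_w$, and so $\ell(\lambda_w)/N_w\leq x_w$. Thus $w$ is large and Theorem \ref{thm:estimates}(1) applies, with error at most $Cx_w^2$ on $G_m$. Up to an error $Cs^2$, the function $\chi_\lambda$ is therefore a product of factors $\tau_w$ and $\bar\tau_w$ whose distances from $1$ add up to at most $Cs$. Expand this product to first order.
\end{proof}

\section{Classification of characters}

\subsection{The factorization theorem}\label{ss:statement}

\begin{dfn}\label{d:linear}
An indecomposable character $\tau\neq1$ is \emph{linear} if its random sequence almost surely has the following form for large $n$:
$$
\lambda(n)=V_n\boxtimes\lambda'(n),\qquad\dim V_n\to\infty,\qquad\chi_{\lambda'(n)}\to1.
$$
Here $V_n$ is a natural module of a factor $G_{w_n}$, and $\lambda'(n)$ is a representation of the product of the other factors. In particular, $\tau=\lim\tau_{V_n}$.
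\end{dfn}

\begin{dfn}
An exponent $\psi$ is \emph{diffuse} if it is purely unbounded and no nonzero exponent $\psi'\leq\psi$ comes from a finitary quotient.
\end{dfn}

\begin{thm}\label{thm:main}
The indecomposable characters of $G$ are exactly the convergent products
\begin{equation}\label{eq:main}
\chi=\prod_\fq\chi_\fq\cdot\prod_i\tau_i\cdot e^{-\psi},
\end{equation}
where $\fq$ runs over the finitary quotients of $\fg$, $\chi_\fq$ is an indecomposable character coming from $\fq$, the $\tau_i$ are linear characters (repetitions allowed), and $\psi$ is a diffuse exponent. The $\chi_\fq$, the multiset $\{\tau_i\}$, and $\psi$ are determined by $\chi$.
\end{thm}

\begin{rem}
The possible $\chi_\fq$ are known, although our proofs do not use their form. If $\dim\fq<\infty$, they are the normalized irreducible characters. For $\mathfrak{su}(\infty)$, they are the restrictions of Voiculescu's characters \cite{Vo}. Indeed, Theorem \ref{thm:estimates}(2) forces $\ell=O(N)$ along a convergent sequence, and then the limit theorem of \cite{VK,OO1} applies to a subsequence. The indecomposable characters of $SO(\infty)$ and $Sp(\infty)$ are $\prod_jF(\sin^2(\theta_j/2))$, where the $\theta_j$ are the rotation angles and
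$$
F(x)=e^{-\gamma x}\prod_i\frac{1-\beta_ix}{1+\alpha_ix},
$$
with nonnegative summable parameters and $\beta_i\leq1$ \cite{Bo2,OO2}. The remaining ones for $Spin(\infty)$ are these times the spin character $\prod_j\cos(\theta_j/2)$. To see this, multiply by the spin character. The result is on the list for $SO(\infty)$ and has $F(1)=0$, so some $\beta_i$ equals $1$.
\end{rem}

We prove Theorem \ref{thm:main} in the next three subsections.

\subsection{Existence of the factorization}

\begin{prop}\label{p:primes}
An indecomposable prime character $\chi$ either comes from a finitary quotient or is linear.
\end{prop}

\begin{proof}
Assume that $\chi$ does not come from a finitary quotient, and let $\chi_{\lambda(n)}\to\chi$. By Proposition \ref{p:khinchin}(2), there are $w_n\in W_n$ such that $\mu_n=\lambda(n)_{w_n}$ satisfies $\chi_{\mu_n}\to\chi$, while the product of the other factors tends to $1$. Let $\ell_n=\ell(\mu_n)$ and $N_n=N_{w_n}$. Then $\ell_n\geq1$ for large $n$.

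We claim that $\ell_ns_m(\tau_{w_n})$ is bounded for each $m$. Only large $w_n$ matter. Since $\chi$ is continuous, Theorem \ref{thm:estimates}(2) gives a neighbourhood of $1$ in $G_m$ on which $\ell_n(1-|\tau_{w_n}|^2)\leq1$ for all large $n$. The claim now follows from Lemma \ref{l:size}(4) and (2).

Suppose that $\ell_n/N_n$ is bounded away from $0$ along a subsequence. Along it, $r_m(w_n)$ is bounded for each $m$. By Lemma \ref{l:finitary}(1), $\chi$ factors through a direct sum of finitary simple Lie algebras. Being indecomposable, it is the product of its restrictions to the summands. Being prime, it comes from one of them, contrary to assumption.

Thus $\ell_n/N_n\to0$, and so $N_n\to\infty$. By the claim and Theorem \ref{thm:estimates}(1),
$$
\tau_{w_n}^{\,p(\mu_n)}\,\bar\tau_{w_n}^{\,q(\mu_n)}\to\chi.
$$
Apply Proposition \ref{p:khinchin}(2) to this product of $\ell_n$ factors. We get $|\tau_{w_n}|\to|\chi|$ and $|\tau_{w_n}|^{\ell_n-1}\to1$. By Lemma \ref{l:size}(2), $|\chi|$ is not identically $1$. So $\ell_n=1$ for large $n$, which means that $\mu_n$ is a natural module.
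\end{proof}

Now let $\chi$ be any indecomposable character, and factor it as in Proposition \ref{p:khinchin}(1). Subtract from $\psi$, one after another, exponents $\psi'$ which come from finitary quotients. At each step, choose $\psi'$ below the current remainder with $D(e^{-\psi'})$ at least half of the supremum of its possible values. These values are summable, so the limit of the remainders is diffuse. For each $\fq$, collect into one character all the factors $e^{-\psi'}$ and $\phi_i$ which come from $\fq$. Replace this character by an indecomposable component as in Lemma \ref{l:replace}; almost every component still comes from $\fq$. The remaining $\phi_i$ are linear by Proposition \ref{p:primes}. Hence $\chi$ has the form (\ref{eq:main}).

\subsection{Indecomposability}
We check condition (3) of Proposition \ref{p:ergodic} for a product (\ref{eq:main}). Fix $g,h\in G_m$, and put $h'=khk^{-1}$ with $k\in G_n$ Haar distributed.

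In a representation $\lambda\in\widehat G_n$, let $e$ be the projection onto the orthogonal complement of the $G_m$-fixed vectors, and let $e'=kek^{-1}$. Then $\tr e=s_m(\chi_\lambda)$, and $1-g$ and $1-h'$ are supported on $e$ and $e'$. Since $1-gh'=(1-g)+g(1-h')$, every character $\phi$ satisfies
\begin{equation}\label{eq:tail}
|1-\phi(gh')|\leq4s_m(\phi).
\end{equation}
The tails of the product are thus uniformly close to $1$, and we may assume that the product is finite. The group $G$ maps onto the product of finitely many distinct simple quotients, so $\prod_\fq\chi_\fq$ is indecomposable. It remains to show that the other factors, evaluated at $gh'$, converge in probability to the products of their values at $g$ and $h$.

Let $\tau$ be linear. If $V$ is a natural module, then $\tau_V(gh')$ has mean $\tau_V(g)\tau_V(h)$. Its variance is at most $C/(\dim V)^2$, by Schur orthogonality as in (\ref{eq:entries}). Applying (\ref{eq:tail}) to $\lambda'(n)$, we find that almost surely
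$$
\int_{G_n}|\chi_{\lambda(n)}(gh')-\tau(g)\tau(h)|\,dk\to0.
$$
Averaging over the random sequence gives $\tau(gh')\to\tau(g)\tau(h)$ in mean.

For $\psi$, note that $|\tr((1-g)(1-h'))|\leq4\|ee'\|_2^2=4\tr(ee')$ in the representation $\lambda$. The mean of $\tr(ee')$ is $s_m(\chi_\lambda)^2$. Therefore
$$
\int_{G_n}|\psi(gh')-\psi(g)-\psi(h)|\,dk\leq4\sum_\lambda\nu_n(\lambda)s_m(\chi_\lambda)^2,
$$
and this tends to $0$ by Lemma \ref{l:unbounded}. Thus every product (\ref{eq:main}) is indecomposable.

\subsection{Uniqueness}\label{ss:unique}
Let $\chi$ be given by (\ref{eq:main}). Fix $m$. For $0<\eta<1$, put
$$
W_n^\eta=\{w\in W_n:\ s_m(\tau_w)\geq\eta\}.
$$
By Corollary \ref{c:linearize}(1),
\begin{equation}\label{eq:heavy}
\text{if }\lambda_w\neq1\text{ for some }w\in W_n^\eta,\text{ then }s_m(\chi_\lambda)\geq c\eta.
\end{equation}
Let $g\in G_m$ and $S\subseteq W_n$, and let $k\in G_n$ have trivial components outside $W_n^\eta$. By (\ref{eq:subproduct}) and (\ref{eq:heavy}), every character $\phi$ satisfies
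\begin{equation}\label{eq:dominate}
|1-\phi(g_S)|\leq Cs_m(\phi),\qquad|1-\phi(k)|\leq Cs_m(\phi)/\eta.
\end{equation}
At such elements, we may therefore pass to the limit in (\ref{eq:main}) factor by factor.

\begin{lem}\label{l:diffuse}
Let $\psi$ be diffuse. As $n\to\infty$, we have $\psi(k)\to0$ uniformly over the elements $k$ above. If $\fq$ is a finitary quotient, then also $\psi(g_{W_n(\fq)})\to0$ uniformly on $G_m$.
\end{lem}

\begin{proof}
By (\ref{eq:heavy}), $|\psi(k)|\leq2\nu_n\{\lambda:s_m(\chi_\lambda)\geq c\eta\}$, which tends to $0$ by Lemma \ref{l:unbounded}. Next let $S=W_n(\fq)$, with complement $T$. Then
$$
\psi(g_S)+\psi(g_T)-\psi(g)=\sum_\lambda\nu_n(\lambda)\big(1-\chi_{\lambda_S}(g)\big)\big(1-\chi_{\lambda_T}(g)\big).
$$
This converges to $0$ by (\ref{eq:subproduct}) and Lemma \ref{l:unbounded}. By (\ref{eq:summand}), every subsequence of the exponents $g\mapsto\psi(g_S)$ has a limit point $\psi'\leq\psi$. It comes from $\fq$, so it is zero.
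\end{proof}

We now recover the three kinds of factors from $\chi$.

\smallskip
\emph{The characters $\chi_\fq$.} Take $S=W_n(\fq)$. Then $\chi_\fq(g_S)=\chi_\fq(g)$. For $\fq'\neq\fq$, we have $\chi_{\fq'}(g_S)=1$ for large $n$, by Lemma \ref{l:finitary}(3). Let $\tau$ be linear, and choose $m'$ with $s_{m'}(\tau)>0$. In the notation of Definition \ref{d:linear}, $r_{m'}(w_n)\to\infty$, so $w_n\notin S$ for large $n$ by Lemma \ref{l:finitary}(2). Applying (\ref{eq:subproduct}) to $\lambda'(n)$ and averaging gives $\tau(g_S)\to1$. Together with Lemma \ref{l:diffuse}, this shows that
$$
\chi_\fq(g)=\lim_{n\to\infty}\chi(g_{W_n(\fq)}).
$$

\smallskip
\emph{The exponent $\psi$.} Let $\mathcal{F}$ be a finite set of finitary quotients. Let $T$ be the union of $W_n^\eta$ and the sets $W_n(\fq)$ for $\fq\in\mathcal{F}$, and let $S$ be its complement. By Lemmas \ref{l:diffuse} and \ref{l:size}(3), $\sum\nu_n(\lambda)s_m(\chi_{\lambda_T})\to0$. Hence $\psi(g_S)\to\psi(g)$. We have $\chi_\fq(g_S)=1$ for $\fq\in\mathcal{F}$. If $s_m(\tau_i)>\eta$, then the factor $w_n$ belonging to $\tau_i$ eventually lies in $W_n^\eta$, and so $\tau_i(g_S)\to1$. By (\ref{eq:dominate}),
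$$
\limsup_n|\chi(g_S)-e^{-\psi(g)}|\leq C\sum_{\fq\notin\mathcal{F}}s_m(\chi_\fq)+C\sum_{s_m(\tau_i)\leq\eta}s_m(\tau_i).
$$
The right side tends to $0$ as $\mathcal{F}$ grows and $\eta\to0$. So $\chi$ determines $e^{-\psi}$, and hence $\psi$.

\smallskip
\emph{The characters $\tau_i$.} Let $F$ be a continuous function from the characters of $G_m$ to the closed unit disc, such that $F(\bar\phi)=\overline{F(\phi)}$, and $F(\phi)=1$ whenever $s_m(\phi)<\eta$. Fix $R>248$. For each $w\in W_n^\eta$ with $N_w\geq R$, choose $k_w$ in a maximal torus of $G_w$ with
$$
|\tau_w(k_w)-F(\tau_w|_{G_m})|\leq C/N_w.
$$
This is possible because every point of the disc is the mean of two points of the circle, and because the prescribed value is real if $G_w$ is orthogonal or symplectic. Let $k\in G_n$ have these components, and $1$ elsewhere.

For a linear character, $\lambda'(n)$ is eventually trivial on all factors in $W_n^\eta$, by (\ref{eq:heavy}). Hence $\tau_i(k)\to F(\tau_i|_{G_m})$. Also $\psi(k)\to0$. By Lemma \ref{l:finitary}(2), $\chi_\fq(k)=1$ for all $n$ once $R$ is large in terms of $\fq$. Letting $n\to\infty$ and then $R\to\infty$, we see that $\chi$ determines the finite product $\prod_iF(\tau_i|_{G_m})$.

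Given two factorizations and a character $\phi\neq1$ of $G_m$, take $\eta<s_m(\phi)$. Choose $F$ equal to $z$ at $\phi$, to $\bar z$ at $\bar\phi$, and to $1$ at all other members of the two lists, with $z$ real if $\phi=\bar\phi$. Varying $z$ shows that $\phi$ occurs equally often among the $\tau_i|_{G_m}$ in both factorizations. For a linear $\tau$, the multiplicity of $\tau|_{G_m}$ is finite for large $m$ and decreases to the multiplicity of $\tau$. This completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Direct limits of connected Lie groups}
Let $H=\dirlim H_n$ be a direct limit of arbitrary simply connected Lie groups. Let $\fk_n$ be the smallest ideal of $\fh_n$ such that $\fh_n/\fk_n$ is the Lie algebra of a compact group. Then $\fk_n\subseteq\fk_{n+1}$. The finite factor representations of a connected Lie group are finite dimensional \cite{KS}, so every character of $H$ factors through $\fh/\bigcup\fk_n$. We may therefore assume that $H_n=\R^{d_n}\times G_n$, with $G_n$ compact and simply connected. For a character $\chi$ of $G=\dirlim G_n$ and $h\in H$, put
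$$
F_\chi(h)=\lim_{n\to\infty}\int_{G_n}\chi(hkh^{-1}k^{-1})\,dk.
$$

\begin{prop}\label{p:general}
Restriction to $G$ is a bijection from the indecomposable characters of $H$, taken modulo multiplication by one-dimensional characters, onto the indecomposable characters $\chi$ of $G$ for which $F_\chi$ is continuous at $1$ on each $H_n$.
\end{prop}

\begin{proof}
Let $\chi=\tr\circ\pi$ be indecomposable, and let $M=\pi(G)''$. Conjugation by $h$ preserves $\chi$, so it induces an automorphism $\alpha_h$ of the factor $M$. Averaging $\alpha_h(\pi(k))\,x\,\pi(k)^*$ over $G_n$ defines a decreasing sequence of projections of $L^2(M)$. Thus $F_\chi(h)$ exists and equals $\|x_h\|_2^2$, where $x_h\in M$ is the projection of $1$ onto the space of $x$ with $\alpha_h(y)x=xy$ for all $y\in M$. So $F_\chi(h)>0$ implies $\alpha_h=\Ad u_h$ for a unitary $u_h\in M$, and in that case $F_\chi(h)=|\tr u_h|^2$.

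Let $\tilde\pi$ be a finite factor representation of $H$, with character $\tilde\chi$. Averaging over conjugation by $G_n$ sends $\tilde\pi(H_n)$ into the centre of $\tilde\pi(H_n)''$. Hence only scalars in $\tilde\pi(H)''$ commute with $\tilde\pi(G)$. It follows that $\chi=\tilde\chi|_G$ is indecomposable and that $F_\chi=|\tilde\chi|^2$. For $h$ near $1$, the element $u_h^*\tilde\pi(h)$ is then a scalar. By connectedness, $\tilde\pi(H)\subseteq M$, and $\chi$ determines $\tilde\pi$ up to a one-dimensional character.

Conversely, if $F_\chi$ is continuous at $1$, then $h\mapsto u_h$ is a continuous projective representation of $H$ in $M$. If $h$ and $h'$ commute and $\tr u_h\neq0$, then $u_h$ and $u_{h'}$ commute. The associated central extension of $\fh_n$ by $\R$ therefore splits over the centre of $\fh_n$, and hence splits. So $\R$ meets the derived algebra of the extension of $\fh$ trivially. A complement to $\R$ containing the derived algebra lifts $u$ to a representation of $H$. The lift agrees with $\pi$ on the perfect group $G$.
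\end{proof}

\section{Traces in natural modules}

\subsection{Linear characters and extreme exponents}
Call a nonzero exponent \emph{extreme} if it spans an extreme ray of the cone of exponents. An unbounded extreme exponent is purely unbounded.

\begin{prop}\label{p:natural}
\begin{enumerate}
\item Every purely unbounded exponent is an integral of unbounded extreme exponents.
\item Let $\psi$ be an unbounded extreme exponent, or let $\psi=1-\tau$ with $\tau$ linear. Then there are $t_n>0$ and natural modules $V_n$ of $G_n$, for all large $n$, such that $t_n\Tr_{V_n}(1-g)\to\psi(g)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Choose positive functions $\omega_m$ on $\widehat G_m$, tending to infinity, such that $\sum_{m,\lambda}\omega_m(\lambda)\nu_m(\lambda)\leq1$. The exponents satisfying this inequality form a compact metrizable convex set, whose nonzero extreme points are extreme exponents. By Choquet's theorem, $\psi$ is an integral of these. For each $R$, the extreme exponents bounded by $R$ contribute a bounded summand of $\psi$, which must be zero.

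(2) For $\psi=1-\tau$, this is part of the definition. Let $\psi$ be unbounded and extreme. Sum Corollary \ref{c:linearize}(2) against $\nu_n$ over the $\lambda$ with $s_m(\chi_\lambda)\leq\eps_0$. By Lemma \ref{l:unbounded}, both the errors and the omitted terms tend to $0$ on $G_m$. Letting $m$ grow slowly with $n$, we obtain numbers $t_{n,V}\geq0$ with
$$
\sum_Vt_{n,V}(1-\tau_V)\to\psi,
$$
where $V$ runs over the natural modules of $G_n$.

Fix $m$ with $\langle\psi\rangle_m>0$. Let $a$ and $a_V$ be the probability measures on $\widehat G_m\setminus\{1\}$ attached to $\psi/\langle\psi\rangle_m$ and to $(1-\tau_V)/s_m(\tau_V)$, when $s_m(\tau_V)\neq0$. Fix $\mu\in\widehat G_m\setminus\{1\}$ and $\eps>0$, and keep only the terms with $a_V(\mu)>a(\mu)+\eps$. By (\ref{eq:summand}) and extremality, these partial sums have limit points, all of which are multiples of $\psi$. Comparing coefficients of $\mu$ shows that the multiples are zero. The same holds for the terms with $a_V(\mu)<a(\mu)-\eps$. So for all large $n$, some $a_V$ is close to $a$ on any given finite set, and hence close to $a$ in total variation. A diagonal argument in $m$ finishes the proof.
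\end{proof}

\begin{cor}\label{c:width}
Suppose that infinitely many $G_n$ have at most $d$ simple factors. Then there are linear characters $\tau_1,\dots,\tau_a$ and exponents $\psi_1,\dots,\psi_b$, with $a+b\leq2d$, such that every indecomposable character has the form
$$
\prod_\fq\chi_\fq\cdot\tau_1^{p_1}\cdots\tau_a^{p_a}\cdot e^{-t_1\psi_1-\cdots-t_b\psi_b},\qquad p_i\in\Z_{\geq0},\ t_j\in\R_{\geq0}.
$$
\end{cor}

\begin{proof}
Distinct linear characters $\tau$ give distinct rays $\R_{>0}(1-\tau)$, since they are indecomposable. In Proposition \ref{p:natural}(2), distinct rays require distinct $V_n$ for all large $n$. Infinitely many $G_n$ have at most $2d$ natural modules.
\end{proof}

The next proposition shows that a linear character is the pullback of the trace under a homomorphism with dense image in a full unitary group.

\begin{prop}\label{p:dense}
Let $\tau=\tr\circ\pi$ be linear, and let $M_\R$ be the weakly closed real span of $\pi(G)$. Then $\pi(G)$ is $\|\cdot\|_2$-dense in the unitary group of $M_\R$.
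\end{prop}

\begin{proof}
Let $u\in M_\R$ be unitary. Choose $m$ with $s_m(\tau)>\eta>0$ and an element $x$ of the real group algebra of $G_m$ with $\|\pi(x)-u\|_2<\eps$. For large $w$, the image $x_w$ of $x$ in $\End V_w$ lies in the real span of $G_w$, which is a full real, complex, or quaternionic matrix algebra. Polar decomposition, followed by a rank one correction of the determinant, gives $k_w\in G_w$ with
$$
\|k_w-x_w\|_2\leq\||x_w|-1\|_2+2N_w^{-1/2}.
$$
Let $k\in G_n$ have these components for the large $w\in W_n^\eta$, and $1$ elsewhere. Almost surely, $k$ acts on $V_n\boxtimes\lambda'(n)$ as $k_{w_n}\otimes1$ for large $n$, by (\ref{eq:heavy}). Since $\chi_{\lambda'(n)}\to1$, the action of $x$ on this space is $\|\cdot\|_2$-close to its action on the factor $V_n$ alone. Since $\tau_{V_n}\to\tau$, we obtain
$$
\limsup_n\|\pi(k)-\pi(x)\|_2\leq\||\pi(x)|-1\|_2\leq\|\pi(x)-u\|_2<\eps. \qedhere
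$$
\end{proof}

\subsection{Chains of simple groups}
Suppose now that every $\fg_n$ is simple and that $\fg$ is not finitary. Then $\fg$ has no finitary quotients. For large $n$, let $V_n$ be a natural module of $G_n$, and put
$$
N_n=\dim V_n,\qquad r_n=\dim(\fg_1V_n),\qquad f_n(g)=\Tr_{V_n}(1-g)/r_n.
$$
Since $\fg_m$ is spanned by $\dim\fg_m$ conjugates of $\fg_1$, we have $1\leq\langle f_n\rangle_m\leq\dim\fg_m$. Hence $(f_n)$ has a convergent subsequence if and only if, along some subsequence and for each $m$, the distributions of the irreducible $G_m$-types in $\fg_mV_n$, weighted by dimension, form a tight family.

\begin{thm}\label{thm:simple}
If no subsequence of $(f_n)$ converges, then $1$ is the only character of $G$. Otherwise, after replacing some of the $V_n$ by their duals, the limits $f=\lim f_n$ and $\theta=\lim r_n/N_n$ exist, and the indecomposable characters are as follows.
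\begin{enumerate}
\item If $\theta>0$, they are $\tau^p\bar\tau^q$, with $\tau=1-\theta f$ and $p,q\in\Z_{\geq0}$.
\item If $\theta=0$, they are $e^{-af-b\bar f}$, with $a,b\in\R_{\geq0}$.
\end{enumerate}
\end{thm}

\begin{proof}
A limit point $f$ of $(f_n)$ gives a character $e^{-f}\neq1$. Conversely, suppose there is a character other than $1$. By Theorem \ref{thm:main} and Proposition \ref{p:natural}(1), there is an exponent $\psi$ as in Proposition \ref{p:natural}(2). The conjugates of $G_1$ generate $G$, so $\langle\psi\rangle_1>0$. After dualizing some $V_n$, we therefore have $f_n\to f=\psi/\langle\psi\rangle_1$. The only natural modules are $V_n$ and $V_n^*$, so every exponent as in Proposition \ref{p:natural}(2) is a multiple of $f$ or $\bar f$.

If $f$ is bounded, then $\psi=1-\tau$, where $\tau=\lim\tau_{V_n}$ is linear. Hence $r_n/N_n\to s_1(\tau)>0$. The only linear characters are $\tau$ and $\bar\tau$, and the only diffuse exponent is $0$. If $f$ is unbounded, then the bound $|f_n|\leq2N_n/r_n$ forces $r_n/N_n\to0$. There are no linear characters, and the diffuse exponents are the $af+b\bar f$, by Proposition \ref{p:natural}(1) and Lemma \ref{l:unbounded}. Now apply Theorem \ref{thm:main}.
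\end{proof}

\begin{exam}\label{ex:wedge}
Let $G_n=SU(N_n)$, with $N_1\geq10$.

(a) If $V_{n+1}=V_n\oplus V_n$, then $\theta=1$, and we recover the list $\tau^p\bar\tau^q$ of \cite{EI}.

(b) Let $V_{n+1}=\Lambda^2V_n$. Case (1) of the theorem would give $|\tau|=|\tau|^2$, and hence $\tau=1$. Case (2) is also impossible: Corollary \ref{c:linearize}(2) shows that $r_n/N_n$ nearly doubles at each step once these ratios are small. So $1$ is the only character.

(c) Let $N_{n+1}=N_n^3$, and let $V_{n+1}$ be the sum of $\Lambda^2V_n$ and a trivial module. The functions $a_n(g)=\Tr_{V_n}(1-g)$ satisfy
$$
a_{n+1}(g)=N_na_n(g)-\tfrac12a_n(g)^2-\tfrac12a_n(g^2).
$$
For $m<n$, we have $|a_n|\leq N_{n-1}^2$ on $G_m$. So $a_{n+1}/N_n$ differs from $a_n$ by a relative error of at most $1/N_{n-1}$ in the uniform norm on $G_m$. These errors are summable, so $f_n\to f$. Also $\theta=0$. On $G_m$, the function $f$ is a multiple of $\Tr_{\Lambda^2V_m}(1-g)$ up to a relative error $C/N_m$, so $f\neq\bar f$. Thus $G$ has a two-parameter family of indecomposable characters. In contrast, $\fg$ is not diagonal, so by \cite{PP} the augmentation ideal is the only nonzero proper ideal of $U(\fg\otimes\C)$.
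\end{exam}

\section{Invariant measures on $\fg^*$}

\subsection{Projections of coadjoint orbits}
We now turn to invariant Borel probability measures $\mu$ on $\fg^*=\invlim\fg_n^*$. Put $\hat\mu(X)=\int e^{i\xi(X)}d\mu(\xi)$ for $X\in\fg$. The \emph{covariance} of $\mu$ is the invariant quadratic form $X\mapsto\int\xi(X)^2d\mu$, when this is finite. The mean of $\mu$ is then zero, since $\fg=[\fg,\fg]$.

The analogue of Proposition \ref{p:ergodic} is again standard \cite[\S3]{OV}. Every $\mu$ is an integral of ergodic measures, and $\mu$ is ergodic if and only if
\begin{equation}\label{eq:ergodic}
\int_{G_n}\hat\mu(X+\Ad(k)Y)\,dk\to\hat\mu(X)\hat\mu(Y)\qquad(X,Y\in\fg).
\end{equation}
An ergodic measure is a weak limit of normalized Liouville measures of coadjoint orbits of the groups $G_n$.

A nonnegative invariant quadratic form $B$ on $\fg$ satisfies $B|_{\fg_n}=\sum_{w\in W_n}b_w\kappa_w$. Such forms correspond exactly to the nonnegative solutions of
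$$
b_v=\sum_{w\in W_{n+1}}j(v,w)b_w\qquad(v\in W_n).
$$
The proof of the next lemma uses Stein's method for eigenfunctions, as in Meckes \cite{Me}.

\begin{lem}\label{l:clt}
Let $\mu$ be the normalized Liouville measure of a coadjoint orbit of $G_n$, with covariance $B=\sum b_w\kappa_w$. Let $X\in\fg_m$, where $m\leq n$.
\begin{enumerate}
\item $\int\xi(X)^4d\mu\leq CB(X)^2$.
\item Suppose that $\sum_wb_wj_m(w)\leq\beta$, and that $b_w\leq\eps$ whenever $j_m(w)\neq0$. Then
$$
|\hat\mu(X)-e^{-B(X)/2}|\leq C(m,X,\beta)\,\eps^{1/6}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Identify $\fg_n^*$ with $\fg_n$ by minus the Killing form $(\cdot,\cdot)$, and let $A=\Ad(k)A_0$ run over the orbit. The function $f(k)=(A,X)$ satisfies $-\Delta f=f$. So (1) follows from (\ref{eq:hyper}).

Put $\varphi(t)=\E e^{itf}$. Integration by parts gives $\varphi'(t)=-t\,\E(|\nabla f|^2e^{itf})$ and $\E|\nabla f|^2=B(X)$. Thus $|\varphi'(t)+tB(X)\varphi(t)|^2\leq\Var(|\nabla f|^2)$ for $0\leq t\leq1$, and so
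$$
|\varphi(1)-e^{-B(X)/2}|^2\leq\Var(|\nabla f|^2).
$$
We have $|\nabla f|^2=|[A,X]|^2$, and the gradient of this function has norm $2|[A,[X,[A,X]]]|$. By (\ref{eq:poincare}),
$$
\Var(|\nabla f|^2)\leq16\,B(X)\max_w\|\ad A_w\|^2\,\|\ad X_w\|^2,
$$
where $\|\cdot\|$ is the operator norm.

If $h_w$ is the dual Coxeter number, then $b_w=4h_w^2\kappa_w(A_w)/\dim\fg_w$. Since $\dim\fg_w\leq Ch_w^2$, we get $\|\ad A_w\|^2\leq2\kappa_w(A_w)\leq Cb_w$. Next, on an irreducible $\fg_m$-module of highest weight $\omega$, the operator $X$ has norm at most $C(X)|\omega|$. The sum of the Dynkin indices of this module is at least $c_m|\omega|^3$, because its Casimir eigenvalue is at least $c_m|\omega|^2$ and its dimension is at least $c_m|\omega|$. Applying this to the constituents of $V_w$ gives $\|\ad X_w\|\leq C(m,X)\,j_m(w)^{1/3}$. Finally, $b_wj_m(w)^{2/3}\leq\beta^{2/3}\eps^{1/3}$, and (2) follows.
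\end{proof}

By (1) and the Paley-Zygmund inequality, a weakly convergent sequence of Liouville measures has bounded fourth moments on each $\fg_m$, so the covariances converge. In particular, every ergodic measure has finite covariance.

\subsection{Ergodic measures}
Call a product of Fourier transforms \emph{convergent} if the sum of the covariances is finite at each $X\in\fg$. Call a nonnegative invariant form $B$ \emph{diffuse} if no nonzero invariant form $B'$ with $0\leq B'\leq B$ comes from a finitary quotient.

\begin{thm}\label{thm:measures}
The Fourier transforms of the ergodic invariant probability measures on $\fg^*$ are exactly the convergent products
$$
\hat\mu=\prod_\fq\hat\mu_\fq\cdot e^{-B/2},
$$
where $\mu_\fq$ is an ergodic invariant probability measure on $\fq^*\subseteq\fg^*$ for each finitary quotient $\fq$, and $B$ is diffuse. The $\mu_\fq$ and $B$ are determined by $\mu$.
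\end{thm}

If $\dim\fq<\infty$, then $\mu_\fq$ is the Liouville measure of an orbit. For the infinite classical groups, the ergodic measures are described in \cite{Pi,OV}.

\begin{proof}
Let $\mu$ be ergodic. Then $\hat\mu=\lim\prod_{w\in W_n}\phi_w$, where $\phi_w$ is the transform of an orbit of $G_w$, with covariance $b_w\kappa_w$. For each $m$, there is $\beta_m>0$ such that $\sum_{w\in W_n}b_wj_m(w)\leq\beta_m$ for all $n\geq m$. List $W_n$ as $w(n,1),w(n,2),\dots$ in decreasing order of $\sum_{m\leq n}2^{-m}b_wj_m(w)/\beta_m$, and pad the list with trivial factors. Along a subsequence, each $\phi_{w(n,i)}$ converges to some $\phi_i$, together with its covariance.

If $w=w(n,i)$ with $i>k$ and $j_m(w)\neq0$, then $b_w\leq2^m\beta_m/k$. By Lemma \ref{l:clt}, the product over $i>k$ differs from the Gaussian with the same covariance by $O(k^{-1/6})$ at each $X$, uniformly in $n$. Hence $\hat\mu=e^{-B/2}\prod\phi_i$, where $B$ is the covariance of $\mu$ minus the covariances of the $\phi_i$.

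If $b_{w(n,i)}\to0$, then $\phi_i$ is Gaussian by the same lemma, and we absorb it into $B$. Otherwise, $j_m(w(n,i))$ is bounded for each $m$ along a subsequence. By Lemma \ref{l:finitary}(1), $\phi_i$ then factors through a direct sum of finitary simple Lie algebras. As in Lemma \ref{l:replace}, we may replace $\phi_i$ by an ergodic component which agrees with it near $0$, and so has the same covariance. By (\ref{eq:ergodic}), this component is a product over the simple summands. Now subtract from $B$, by exhaustion as before, forms coming from finitary quotients until the remainder is diffuse. Collect the factors coming from each $\fq$, and pass to ergodic components once more. This gives the required form of $\hat\mu$.

For the converse, let $B=\sum b_w\kappa_w$ be diffuse. We claim that for each $m$,
\begin{equation}\label{eq:small}
\max\{b_w:\ w\in W_n,\ j_m(w)\neq0\}\to0.
\end{equation}
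Otherwise there are infinitely many such $w_n$ with $b_{w_n}\geq\eps$, and $j_{m'}(w_n)$ is then bounded for every $m'$. A subsequence of the forms $\eps\kappa_{w_n}$ converges to a nonzero form $B'\leq B$. By Lemma \ref{l:finitary}(1), $B'$ is a sum of forms coming from finitary quotients, which is a contradiction.

For $X,Y\in\fg_m$, the bilinear form associated with $B$ satisfies
$$
\int_{G_n}B(X,\Ad(k)Y)^2\,dk=\sum_{w\in W_n}\frac{B(X_w)B(Y_w)}{\dim\fg_w}.
$$
The terms with $\dim\fg_w\geq R$ add up to at most $B(X)B(Y)/R$. For the other terms, $j_m(w)$ is bounded, so $B(X_w)\to0$ uniformly by (\ref{eq:small}). Thus $B(X+\Ad(k)Y)\to B(X)+B(Y)$ in probability. Finite products of the $\hat\mu_\fq$ satisfy (\ref{eq:ergodic}), and the tails of the product are uniformly close to $1$ at $X+\Ad(k)Y$. So $\hat\mu$ satisfies (\ref{eq:ergodic}), and $\mu$ is ergodic.

Finally, let $S=W_n(\fq)$. Then $B(X_S)\to0$ by (\ref{eq:small}) and Lemma \ref{l:finitary}(2). For $\fq'\neq\fq$, the number $|1-\hat\mu_{\fq'}(X_S)|$ vanishes for large $n$, and it is bounded by the covariance of $\mu_{\fq'}$ at $X$. Hence $\hat\mu_\fq(X)=\lim\hat\mu(X_S)$. Subtracting covariances then determines $B$.
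\end{proof}

\begin{cor}\label{c:gauss}
Suppose that every $\fg_n$ is simple and that $\fg$ is not finitary. Let $\kappa$ be a positive definite invariant form on $\fg$, which is unique up to a scalar. The ergodic invariant probability measures on $\fg^*$ are exactly the Gaussian measures with covariance $t\kappa$, for $t\geq0$. \qed
\end{cor}

\begin{rem}
Suppose that the function $f$ of Theorem \ref{thm:simple} exists and is twice differentiable, and take its Hessian at $1$ as $\kappa$. Assign to an indecomposable character $\chi$ the Gaussian measure whose covariance is the Hessian of $-\log\chi$. This gives $t=(p+q)\theta$ in case (1) of that theorem, and $t=a+b$ in case (2). In the first case, only a discrete set of the measures in Corollary \ref{c:gauss} corresponds to characters, as for the orbits of a compact group. In the second case they all do.
\end{rem}

\begin{thebibliography}{OO2}

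\bibitem[BE]{BE} D.~Bakry and M.~\'Emery, \emph{Diffusions hypercontractives}, S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math., vol.~1123, Springer, 1985, 177--206.

\bibitem[Bo1]{Bo1} R.~P.~Boyer, \emph{Infinite traces of AF-algebras and characters of $U(\infty)$}, J. Operator Theory \textbf{9} (1983), 205--236.

\bibitem[Bo2]{Bo2} R.~P.~Boyer, \emph{Characters and factor representations of the infinite dimensional classical groups}, J. Operator Theory \textbf{28} (1992), 281--307.

\bibitem[CL]{CL} M.~Colarusso and M.~Lau, \emph{Lie-Poisson theory for direct limit Lie algebras}, J. Pure Appl. Algebra \textbf{220} (2016), 1489--1516.

\bibitem[DP]{DP} I.~Dimitrov and I.~Penkov, \emph{Locally semisimple and maximal subalgebras of the finitary Lie algebras $gl(\infty)$, $sl(\infty)$, $so(\infty)$, and $sp(\infty)$}, J. Algebra \textbf{322} (2009), 2069--2081.

\bibitem[Dy]{Dy} E.~B.~Dynkin, \emph{Semisimple subalgebras of semisimple Lie algebras}, Mat. Sbornik N.S. \textbf{30} (1952), 349--462.

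\bibitem[EI]{EI} T.~Enomoto and M.~Izumi, \emph{Indecomposable characters of infinite dimensional groups associated with operator algebras}, J. Math. Soc. Japan \textbf{68} (2016), 1231--1270.

\bibitem[KS]{KS} R.~V.~Kadison and I.~M.~Singer, \emph{Some remarks on representations of connected groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{38} (1952), 419--423.

\bibitem[Ki]{Ki} A.~A.~Kirillov, \emph{Lectures on the orbit method}, Graduate Studies in Mathematics, vol.~64, Amer. Math. Soc., 2004.

\bibitem[Me]{Me} E.~Meckes, \emph{On the approximate normality of eigenfunctions of the Laplacian}, Trans. Amer. Math. Soc. \textbf{361} (2009), 5377--5399.

\bibitem[OO1]{OO1} A.~Okounkov and G.~Olshanski, \emph{Asymptotics of Jack polynomials as the number of variables goes to infinity}, Internat. Math. Res. Notices (1998), no.~13, 641--682.

\bibitem[OO2]{OO2} A.~Okounkov and G.~Olshanski, \emph{Limits of $BC$-type orthogonal polynomials as the number of variables goes to infinity}, Contemp. Math., vol.~417, Amer. Math. Soc., 2006, 281--318.

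\bibitem[Ol]{Ol} G.~Olshanski, \emph{The problem of harmonic analysis on the infinite-dimensional unitary group}, J. Funct. Anal. \textbf{205} (2003), 464--524.

\bibitem[OV]{OV} G.~Olshanski and A.~Vershik, \emph{Ergodic unitarily invariant measures on the space of infinite Hermitian matrices}, Amer. Math. Soc. Transl. Ser.~2, vol.~175, 1996, 137--175.

\bibitem[Pa]{Pa} K.~R.~Parthasarathy, \emph{Probability measures on metric spaces}, Academic Press, 1967.

\bibitem[PP]{PP} I.~Penkov and A.~Petukhov, \emph{On ideals in the enveloping algebra of a locally simple Lie algebra}, Int. Math. Res. Not. (2015), no.~13, 5196--5228.

\bibitem[Pi]{Pi} D.~Pickrell, \emph{Mackey analysis of infinite classical motion groups}, Pacific J. Math. \textbf{150} (1991), 139--166.

\bibitem[SV]{SV} \c{S}.~Str\u{a}til\u{a} and D.~Voiculescu, \emph{Representations of AF-algebras and of the group $U(\infty)$}, Lecture Notes in Math., vol.~486, Springer, 1975.

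\bibitem[Th]{Th} S.~Thomas, \emph{Characters of inductive limits of finite alternating groups}, Ergodic Theory Dynam. Systems \textbf{40} (2020), 1068--1082.

\bibitem[VK]{VK} A.~M.~Vershik and S.~V.~Kerov, \emph{Characters and factor representations of the infinite unitary group}, Soviet Math. Dokl. \textbf{26} (1982), 570--574.

\bibitem[Vo]{Vo} D.~Voiculescu, \emph{Repr\'esentations factorielles de type $\mathrm{II}_1$ de $U(\infty)$}, J. Math. Pures Appl. \textbf{55} (1976), 1--20.

\bibitem[We]{We} H.~Weyl, \emph{The classical groups}, Princeton University Press, 1939.

\end{thebibliography}

\end{document}
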